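\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The largest secular coefficient]{The largest secular coefficient of a random unitary matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using deformed Verblunsky coefficients, we find the limit law of the height $\mathcal H_N$ of the characteristic polynomial of a Haar distributed matrix in $U(N)$, that is, of the largest modulus of its coefficients:
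$$\lim_{N\to\infty}\PP\big(\mathcal H_N\le x(\log N)^{1/4}\big)=\exp\Big(-\frac1{\sqrt\pi\,x^2}\Big),\qquad x>0.$$
In the Killip--Nenciu coupling, $\mathcal H_N^2/\sqrt{\log N}$ converges in probability to the total mass of the critical Gaussian multiplicative chaos.

The same limit holds for the running maximum of the coefficients of the critical holomorphic chaos, which is the Soundararajan--Zaman model for sums of random multiplicative functions. This gives the exact constant, in probability, for the large fluctuations of that model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The secular coefficients.}
Let $U$ be Haar distributed in $U(N)$ and write
$$\det(\mathrm{Id}-zU)=\sum_{n=0}^Nc_nz^n .$$
The $c_n$'s are called the secular coefficients of $U$. They were studied in quantum chaos by Haake et al.\ \cite{Haake}, and they are the matrix counterpart of normalized character sums. One has $\E|c_n|^2=1$ and $|c_{N-n}|=|c_n|$. Diaconis and Gamburd \cite{DG} expressed their moments through magic squares and asked how they behave when $n$ grows with $N$.

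For fixed $n$, $c_n$ converges in law to the coefficient $A(n)$ defined by
\begin{equation}\label{hmc}
\sum_{n\ge0}A(n)z^n=\exp\Big(\sum_{k\ge1}\frac{\mathcal N_k}{\sqrt k}z^k\Big),
\end{equation}
where the $\mathcal N_k$'s are independent standard complex Gaussians. This is the critical holomorphic chaos of Najnudel, Paquette and Simm \cite{NPS}. It is also the model of Soundararajan and Zaman \cite{SZ} for Harper's theorem \cite{H20} on the low moments of random multiplicative functions.

A single coefficient is small. Indeed, $\E|A(n)|$ is of order $(\log n)^{-1/4}$ \cite{NPS,SZ}, and the middle coefficient $c_{\lfloor N/2\rfloor}$ tends to $0$ \cite{NPS}. Following the subcritical result of \cite{NPSV}, Atherfold and Najnudel \cite{AN} found the limit law of $(\log n)^{1/4}A(n)$, and that of $(\log n)^{1/4}c_n$ when $N\gg n\sqrt{\log n}\log\log n$.

Less is known about the largest coefficients. For random multiplicative functions this is the classical problem of large fluctuations, and Harper \cite{H23} proved a lower bound with exponent $1/4$. Gerspach \cite{Ger} adapted it to \eqref{hmc}: if $V(n)\to\infty$, then almost surely $|A(n)|\ge(\log n)^{1/4}/V(n)$ infinitely often. Almost sure upper bounds by a power of $\log n$ are due to Caich \cite{Caich}, and \cite{OV} points to more recent sharp almost sure estimates. We know of no asymptotic equivalent for the maximum in any of these models, and of no earlier determination of the order of the following quantity.

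\begin{defn}
The height of the characteristic polynomial is $\mathcal H_N=\max_{0\le n\le N}|c_n|$.
\end{defn}

Our aim is to prove (Theorem \ref{main}) that, on a suitable probability space,
$$\frac{\mathcal H_N^2}{\sqrt{\log N}}\longrightarrow\M,\qquad
\frac{\max_{n\le N}|A(n)|^2}{\sqrt{\log N}}\longrightarrow\M\qquad\text{in probability},$$
where $\M$ is the mass of the critical chaos, recalled below. This is the answer one would get for $N$ independent complex Gaussians of variance $\M/\sqrt{\log N}$.

Two things stand in the way of such a comparison. The correlations between coefficients are governed by a measure which becomes concentrated on a set of dimension zero, and they must be bounded at all large lags at once. Moreover, rare peaks of the polynomial can inflate the variance by a constant factor at some of the $\log N$ intermediate scales, and these peaks must be shown not to affect the maximum.

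\subsection{Orthogonal polynomials on the unit circle.}
Integrals over the unit circle $\TT$ and the norms $\|\cdot\|_p$ refer to normalized arc length. Let $(\alpha_k)_{k\ge0}$ be independent and rotation invariant, with $|\alpha_k|^2$ of law Beta$(1,k+1)$. Let $\eta$ be independent of them and uniform on $\TT$. We set $\F_k=\sigma(\eta,\alpha_0,\dots,\alpha_{k-1})$ and
$$s_k=\E|\alpha_k|^2=\frac1{k+2},\qquad\Lambda_k=\prod_{j<k}(1+s_j)=\frac{k+2}2 .$$
Let $\Phi_k$ be the monic orthogonal polynomials with Verblunsky coefficients $(\alpha_k)$, see \cite{Simon}. For $P_k=\Phi_k^*$ and $Q_k=z\Phi_k$, the Szeg\H o recursion reads
$$P_0=1,\quad Q_0=z,\qquad P_{k+1}=P_k-\alpha_kQ_k,\quad Q_{k+1}=z(Q_k-\ov\alpha_kP_k).$$
On the closed disk, $P_k\ne0$ and $|Q_k|\le|P_k|$. On $\TT$, $Q_k=z^{k+1}\ov{P_k}$. We write $P_k=\sum_ma_k(m)z^m$. Three known results will be used.

\begin{prop}[Killip--Nenciu \cite{KN}; see {\cite[(2.2)]{CMN}}]
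The polynomial $P_{N-1}-\eta Q_{N-1}$ has the law of $\det(\mathrm{Id}-zU)$.
\end{prop}

From now on we therefore take
\begin{equation}\label{cn}
c_m=a_{N-1}(m)-\eta\,\ov{a_{N-1}(N-m)} .
\end{equation}

\begin{prop}[{\cite[Proposition 3.1]{CN}}, \cite{JS,Remy,APS}]\label{gauss}
Almost surely, $P_k$ converges locally uniformly in the open disk to a function $P_\infty=\sum A(n)z^n$ of the form \eqref{hmc}. As $r\uparrow1$,
$$(1-r^2)\sqrt{-\log(1-r^2)}\int|P_\infty(rz)|^2\longrightarrow\M\quad\text{in probability},$$
and $1/(\sqrt\pi\,\M)$ is a standard exponential variable.
\end{prop}

This normalization is that of \cite[Theorem 1 and Proposition 1]{AN}.

\begin{prop}[Chhaibi--Madaule--Najnudel \cite{CMN}; see also \cite{PZ}]\label{cmn}
The sequence $k^{-1}(\log k)^{3/4}\|P_k\|_\infty$, $k\ge2$, is tight.
\end{prop}

The idea we build on is due to Bourgade, Nikeghbali and Rouault \cite{BNR}. Once the Verblunsky coefficients are rotated by the appropriate phases, the value of the polynomial at a point of $\TT$ is a product of independent factors. These factors remain independent when the law is sampled by a power of that value. We use this at every point of $\TT$, with the power $2$, because by Parseval's identity this sampling describes the quadratic statistics of the coefficients.

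\subsection{Organization of the paper.}
Section 2 introduces the deformed coefficients and the random walk that they define under sampling. In Section 3 we compute the bracket of the martingale $k\mapsto a_k(m)$, uniformly in $m$ (Proposition \ref{bracket}). Section 4 deals with the two obstacles described above: the intermediate scales (Proposition \ref{scales}) and the correlations (Proposition \ref{auto}). Section 5 contains the main theorem and its proof.

Throughout, $N\to\infty$ and $\ell=\log N$. A dyadic integer is a power of $2$, and ``w.h.p.'' means with probability tending to $1$. The symbols $O_\PP$ and $o_\PP$ have their usual meaning, and the constants $C$ may change from line to line. We let $L$ be the dyadic integer in $[\ell^\theta,2\ell^\theta)$. Here $\theta>0$ is an absolute constant, so small that $L^C=o(\ell^{1/100})$ for each of the finitely many exponents $C$ that occur. None of these exponents depends on $\theta$.

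\section{Deformed Verblunsky coefficients and sampling}

\subsection{Analytical properties}
We shall cut $P_M$ into pieces and let each piece evolve separately.

\begin{defn}
Let $f$ be an $\F_M$-measurable bounded function on $\TT$. The solution issued from $f$ at time $M$ is given by
$$f_M=f,\qquad f_{k+1}=f_k-\alpha_kf_k^\sharp,\qquad f_k^\sharp(z)=z^{k+1}\ov{f_k(z)} .$$
Its deformed Verblunsky coefficients at $z\in\TT$ are $\gamma_k(z)=\alpha_kf_k^\sharp(z)/f_k(z)$, with $\gamma_k(z)=\alpha_k$ if $f(z)=0$.
\end{defn}

The map $f\mapsto f_k$ is real linear, and $(P_k)_{k\ge M}$ is the solution issued from $P_M$. For this solution and $z=1$, the $\gamma_k$'s are the conjugates of the coefficients defined in \cite[Section 2.1]{BNR}. We have
\begin{equation}\label{prod}
f_{k+1}=(1-\gamma_k)f_k,\qquad f_{k+1}^\sharp=z(1-\ov\gamma_k)f_k^\sharp .
\end{equation}
By rotation invariance, $\gamma_k(z)$ is independent of $\F_k$ and has the law of $\alpha_k$. Since $\E|\alpha_k|^{2p}\le p!\,s_k^p$ for integers $p$, it follows that for $1\le M\le k$ and $p\ge1$,
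\begin{equation}\label{mom}
\E[|f_k(z)|^2\mid\F_M]=\frac{\Lambda_k}{\Lambda_M}|f(z)|^2,\qquad
\E[|f_k(z)|^p\mid\F_M]\le\Big(\frac kM\Big)^{C_p}|f(z)|^p .
\end{equation}

If each $x_k$ is $\F_k$-measurable, we call $\sum s_k|x_k|^2$ the bracket of the sum $\sum\alpha_kx_k$.

\begin{lem}\label{subg}
Let $v>0$ be $\F_M$-measurable, $\Omega_0$ an event and $X$ a complex random variable. Suppose that for every $u\in\TT$, $\Re(uX)$ is the real part of a sum $\sum_{k\ge M}\alpha_kx_k$ whose bracket is at most $v$ on $\Omega_0$. Then for all $\varepsilon,t>0$,
$$\PP\big(|X|^2>(1+\varepsilon)vt,\ \Omega_0\big)\le C_\varepsilon e^{-t}.$$
\end{lem}

\begin{proof}
The bound on the moments of $\alpha_k$ gives $\E e^{\Re(\lambda\alpha_k)}\le e^{|\lambda|^2s_k/4}$. The exponential supermartingale then yields $\PP(\Re(uX)>\sqrt{vt},\,\Omega_0)\le e^{-t}$. Let $u$ range over the roots of unity of a large enough order.
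\end{proof}

For $n\ge1$ we put $\|F\|_{(n)}^2=\int|F(e^{-1/2n}z)|^2=\sum_m|\widehat F(m)|^2e^{-m/n}$.

\begin{lem}\label{disk}
For $K\ge n$ and every integer $p\ge2$,
$$\E\big[\|P_\infty-P_K\|_{(n)}^2\mid\F_K\big]\le\frac{Cn}K\|P_K\|_{(n)}^2,\qquad
\E\Big[\sup_{k\ge n}\|P_k\|_{(n)}^{2p}\,\Big|\,\F_n\Big]\le C_p\|P_n\|_2^{2p}.$$
\end{lem}

\begin{proof}
Fix an integer $p\ge1$ and a point $w$ with $|w|^2=e^{-1/n}$. Let $x_k$ and $y_k$ be the expectations, given $\F_K$, of $|P_k(w)|^{2p}$ and $|P_k(w)|^{2p-2}|Q_k(w)|^2$. Expanding the recursion and using $|Q_k|\le|P_k|$, we get
$$x_k\le x_{k+1}\le x_k+C_ps_ky_k,\qquad y_{k+1}\le e^{-1/n}(y_k+C_ps_kx_k),\qquad y_K\le x_K .$$
Hence $y_k\le t_kx_k$, where $t_k=e^{-(k-K)/n}+C_p\sum_{K\le j<k}e^{-(k-j)/n}s_j$. Since $\sum_{k\ge K}s_kt_k\le C_pn/K$, we obtain $x_k\le x_Ke^{C_pn/K}$. The first claim follows with $p=1$, by orthogonality of martingale increments. The second follows with $K=n$, by the inequalities of Minkowski and Doob.
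\end{proof}

\subsection{The sampled random walk}
The processes
$$Z_k(z)=|P_k(z)|^2/\Lambda_k,\qquad Y_k=\int Z_k$$
are positive martingales of mean $1$. For fixed $z$, let $\PP^*$ be the law with density $Z_k(z)$ on each $\F_k$. By \eqref{prod}, the $\gamma_j(z)$'s are independent under $\PP^*$, and the law of each one is tilted by $|1-\gamma|^2/(1+s_j)$. This is the case $\beta=2$, $\delta=1$ of \cite[Theorem 3.2]{BNR}, with the indices reversed.

The mean of $|1-\gamma|^2\log|1-\gamma|^2$ over the circle $|\gamma|=\rho$ equals $2\rho^2$. Therefore
$$W_k(z)=\sum_{j<k}\Big(\frac2{j+3}-\log|1-\gamma_j(z)|^2\Big)$$
has independent centered increments under $\PP^*$. By a Taylor expansion, the $j$-th increment has variance of order $s_j$ and fourth moment $O(s_j^2)$. In particular the Berry--Esseen theorem applies, and the supremum of the absolute increments has finite mean. Since $|P_k(z)|^2\le(k+1)\|P_k\|_2^2$, we also have, for all $z$,
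\begin{equation}\label{ZW}
Z_k(z)\asymp(k+1)e^{-W_k(z)},\qquad e^{-W_k(z)}\le CY_k .
\end{equation}

\begin{lem}\label{walk}
{\rm(a)} If $a\ge0$ and $k+1\ge2(j+1)$, then
$$\PP^*\Big(\min_{j\le i\le k}(W_i-W_j)\ge-a\Big)\le C(1+a)\Big(\log\frac{k+1}{j+1}\Big)^{-1/2}.$$

{\rm(b)} Let $M_0$ be dyadic, $y\le y'$, and let $\tau$ be the first dyadic $M\ge M_0$ with $W_M\le y$. Summing over dyadic $M$,
$$\E^*\Big[\sum_{M_0\le M<\tau}e^{-W_M}\one_{W_M\ge y'}\,\Big|\,\F_{M_0}\Big]\le C(1+y'-y)^2e^{-y'} .$$
\end{lem}

\begin{proof}
(a) The argument is classical. Let $E$ be the event in question and $X=W_k-W_j$. The overshoot below $-a$ has bounded mean, so optional stopping gives $\E^*[X+a;E]\le a+C$. By Harris' inequality the left side is at least $\PP^*(E)\,\E^*X^+$. The second and fourth moments of $X$ show that $\E^*X^+\ge C^{-1}(\log\frac{k+1}{j+1})^{1/2}$.

(b) Let $u\ge1$. From a position below $y+u$, the walk is below $y$ after $Cu^2$ doublings of time with probability at least $1/4$. So the expected number of dyadic $M<\tau$ with $W_M\le y+u$ is at most $Cu^2$. Sum over unit intervals above $y'$.
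\end{proof}

\begin{prop}\label{tails}
For $t\ge1$ and $k\ge2$,
$$\PP\Big(\sup_{j\ge k}Y_j>\frac t{\sqrt{\log k}}\Big)\le Ct^{-1/3},\qquad
\PP\Big(\max_{2\le j\le k}Y_j\log j>t\sqrt{\log k}\Big)\le Ct^{-1/3}.$$
\end{prop}

\begin{proof}
The event $E=\{\sup_jY_j\le\sqrt t\}$ fails with probability at most $t^{-1/2}$. On $E$, \eqref{ZW} gives $W_j(z)\ge-C-\log t$ for all $j$ and $z$. Lemma \ref{walk}(a) then yields $\E[Y_k;E]\le C(1+\log t)/\sqrt{\log k}$. Hence $\PP(Y_k>t/\sqrt{\log k})\le Ct^{-1/2}$. Use this with $t^{2/3}$ in place of $t$, and apply Doob's inequality from time $k$, to get the first claim. For the second, apply the first to each range $2^{-i-1}\le\log j/\log k\le2^{-i}$ and sum over $i\ge0$.
\end{proof}

\section{The energy of the coefficients}
In this section $(f_k)$ is the solution issued from $f$ at a time $M\ge2$, and
$$\sigma^2=\|f\|_2^2/\Lambda_M,\qquad\kappa^2=M^{-3}\|f\|_4^4\log\ell+\ell^{-10}\sigma^4 .$$
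The quantity $\kappa$ is small compared with $\sigma^2$ when $f$ has no dominant peak. Note that $\sigma^2M^{-1/2}\le C\kappa$.

\subsection{A law of large numbers}

\begin{lem}\label{var}
For $k\ge M$, $\lambda\in\mathbb R$ and $\zeta=e^{\ii\lambda/k}$,
$$\operatorname{Var}\Big(\sum_m|\widehat f_k(m)|^2\zeta^m\,\Big|\,\F_M\Big)\le C\Big(\frac{(1+|\lambda|)k}M\Big)^CM^2\kappa^2 .$$
\end{lem}

\begin{proof}
Put $y=z\ov\zeta$. The sum equals $\int U_k$, where $U_j(z)=\E[f_k(z)\ov{f_k(y)}\mid\F_j]$. Backward induction gives
\begin{equation}\label{pq}
U_j(z)=p_jf_j(z)\ov{f_j(y)}+q_jf_j^\sharp(z)\ov{f_j^\sharp(y)},\qquad|p_j|+|q_j|\le\Lambda_k/\Lambda_j,
\end{equation}
with $p_k=1$, $q_k=0$, $p_j=p_{j+1}+s_j\zeta q_{j+1}$ and $q_j=s_jp_{j+1}+\zeta q_{j+1}$.

Let $\mathcal B$ stand for any bound of the form $C((1+|\lambda|)k/M)^C$. Set $t_j=p_{j+1}+\zeta q_{j+1}$ and $G_j(z)=|f_j(z)f_j(y)|$. The sequence $(s_j|t_j|^2)_{M\le j<k}$ has supremum and total variation at most $\mathcal B/M$. Moreover
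$$U_{j+1}-U_j=-t_jf_j(z)\ov{f_j(y)}\big(\gamma_j(z)+\ov{\gamma_j(y)}\big)+(|\alpha_j|^2-s_j)\,O(\mathcal BG_j),$$
where the last factor is $\F_j$-measurable.

Fix $z,z'$ and put $G=G_M(z)G_M(z')$. By \eqref{mom} and H\"older's inequality, $\E[G_j(z)G_j(z')\mid\F_M]\le\mathcal BG$. With $H_j(z)=f_j^\sharp(z)\ov{f_j(y)}$ and $m_j=\E[H_j(z)\ov{H_j(z')}\mid\F_M]$, we find
$$\operatorname{Cov}\big(U_k(z),U_k(z')\mid\F_M\big)=2\sum_{M\le j<k}s_j|t_j|^2\Re m_j+O(\mathcal BG/M).$$
By \eqref{prod}, $H_{j+1}(z)=zH_j(z)(1-\ov{\gamma_j(z)})(1-\ov{\gamma_j(y)})$. Hence $|m_j|\le\mathcal BG$ and $m_{j+1}=z\ov{z'}m_j+O(\mathcal BG/M)$. A summation by parts now bounds the covariance by
$$\mathcal BG\min\Big(1,\frac1{M|z-z'|}\Big).$$
Integrate over $z$ and $z'$. By the Schur test, the region $|z-z'|\le\ell^{10}/M$ contributes at most $\mathcal BM^{-1}\|f\|_4^4\log\ell$. Its complement contributes at most $\mathcal B\ell^{-10}\|f\|_2^4$.
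\end{proof}

Let $e_k(m)=1-m/(k+1)$ for $0\le m\le k$, and $e_k(m)=0$ otherwise. Denoting by $I$ an interval of integers, we define
$$\Delta_k=\sup_I\Big|\sum_{m\in I}\big(|\widehat f_k(m)|^2-\sigma^2e_k(m)\big)\Big| .$$

\begin{prop}\label{profile}
Suppose that $\widehat f$ is supported in $[-M,2M]$, and let $k\ge M$. For every interval $I$,
\begin{equation}\label{mean}
\Big|\sum_{m\in I}\big(\E[|\widehat f_k(m)|^2\mid\F_M]-\sigma^2e_k(m)\big)\Big|\le C\sigma^2M .
\end{equation}
Moreover $\Delta_k\le C\sigma^2M+\Delta_k'$, where $\Delta'_k$ is $\F_k$-measurable and
$$\E[\Delta_k'^2\mid\F_M]\le C(k/M)^CM^2\kappa^2 .$$
\end{prop}

\begin{proof}
The sequence $x_j(m)=\E[|\widehat f_j(m)|^2\mid\F_M]$ satisfies
$$x_{j+1}(m)=x_j(m)+s_jx_j(j+1-m),$$
and so does $e_j(m)$. In particular $\E|a_j(m)|^2=e_j(m)$ for the solution $P$. Thus $x_j/(\sigma^2\Lambda_j)$ and $e_j/\Lambda_j$ are laws of the same Markov chain, which jumps from $m$ to $j+1-m$ with probability $s_j/(1+s_j)$. Two copies that jump at the same times keep their initial distance, which is at most $2M$. Since $e_k\le1$, this proves \eqref{mean}.

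Take a smooth partition of unity $\varphi_i(m)=\varphi(m/M-i)$ with $\varphi\ge0$ compactly supported. Let $\Delta_k'$ be a constant multiple of
$$\sum_i\Big|\sum_m\varphi_i(m)\big(|\widehat f_k(m)|^2-x_k(m)\big)\Big| .$$
The support of $\widehat f_k$ lies in $[-M,k+M]$, so only $O(k/M)$ terms occur. Write $\varphi_i(m)$ as a Fourier integral of $e^{\ii\lambda m/k}$. Lemma \ref{var} and Minkowski's inequality then give the bound on $\Delta_k'$. Finally, $\one_I$ lies between two sums of $\varphi_i$'s that differ only on two intervals of length $O(M)$. Together with \eqref{mean}, this gives the bound on $\Delta_k$.
\end{proof}

\subsection{The brackets}
In this subsection $a_k(m)=\widehat f_k(m)$, which agrees with our notation when $f_k=P_k$. With $b_k(m)=\ov{a_k(k+1-m)}$, the recursion becomes
\begin{equation}\label{coef}
a_{k+1}(m)=a_k(m)-\alpha_kb_k(m),\qquad b_{k+1}(m+1)=b_k(m)-\ov\alpha_ka_k(m).
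\end{equation}
For $m'=m+h$, define
$$V_K(m,m')=\sum_{M\le k<K}s_kb_k(m)\ov{b_k(m')},$$
$$D_k=D_k(m,m')=\sum_{j<m}\big(a_k(j)\ov{a_k(j+h)}-b_k(j)\ov{b_k(j+h)}\big).$$
Since $|f_k|=|f_k^\sharp|$, $D_k$ vanishes when $m$ lies to the right of the supports of $a_k$ and $b_k$.

A direct expansion of \eqref{coef} gives the Christoffel--Darboux identity in the form
$$b_k(m)\ov{b_k(m')}=D_k-(1-|\alpha_{k-1}|^2)D_{k-1}.$$
Put $\omega_k=s_k-s_{k+1}+s_{k+1}|\alpha_k|^2$. Summing by parts, for $M<J<K$,
\begin{equation}\label{CD}
\sum_{k=J}^{K-1}s_kb_k(m)\ov{b_k(m')}=s_{K-1}D_{K-1}+\sum_{k=J}^{K-2}\omega_kD_k-s_J(1-|\alpha_{J-1}|^2)D_{J-1}.
\end{equation}

\begin{prop}\label{bracket}
If $\widehat f$ is supported in $[-M,2M]$ and $2M\le K\le4L^2M$, then
$$\sup_{m\ge LM}\big|V_K(m,m)-\sigma^2e_K(m)\big|\le\frac{C\sigma^2}L+\Xi,\qquad\E[\Xi^2\mid\F_M]\le CL^C\kappa^2 .$$
\end{prop}

\begin{proof}
Use \eqref{CD} with $J=M+1$, noting that $b_M(m)=D_M=0$. Let $d_k$ be the mean of $D_k(m,m)$ for the solution $P$. It equals $m(k+2-m)/(k+1)$ for $k\ge m-1$, and $0$ otherwise. Both $D_k$ and $d_k$ vanish for $k<LM/2$, and always $|D_k-\sigma^2d_k|\le2\Delta_k$. Taking expectations in \eqref{CD} for $P$, we get
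$$s_{K-1}d_{K-1}+\sum_{k\le K-2}d_k\,\E\omega_k=\E|a_K(m)|^2=e_K(m).$$
Thus $V_K(m,m)-\sigma^2e_K(m)$ is the sum of two terms.

The first is $\sigma^2\sum_ks_{k+1}d_k(|\alpha_k|^2-s_k)$. The sequence $k\mapsto s_{k+1}d_k$ has bounded total variation, uniformly in $m$. So this term is at most $C\sigma^2\max_{k\ge M}|\sum_{j=M}^k(|\alpha_j|^2-s_j)|$, whose conditional $L^2$ norm is $O(\sigma^2M^{-1/2})=O(\kappa)$.

The second vanishes if $K\le LM/2$, and otherwise is at most
$$2s_{K-1}\Delta_{K-1}+2\sum_{LM/2\le k\le K-2}\omega_k\Delta_k .$$
Insert $\Delta_k\le C\sigma^2M+\Delta'_k$. The part $C\sigma^2M$ gives $C\sigma^2/L$, plus a fluctuation of $L^2$ norm $O(\sigma^2M^{-1/2})$. Since $\omega_k$ is independent of $\F_k$ and has $L^2$ norm $O(k^{-2})$, the part $\Delta_k'$ has conditional $L^2$ norm at most $CL^C\kappa$.
\end{proof}

Take now $f=P_M$ with $\log M\sim\ell$, so that $\sigma^2=Y_M=O_\PP(\ell^{-1/2})$. Proposition \ref{cmn} gives $\kappa^2=O_\PP(\ell^{-2}\log\ell)$. Hence, for deterministic $K\in[2M,4L^2M]$,
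\begin{equation}\label{full}
\Delta_K=O_\PP(M\ell^{-1/2}),\qquad\sup_{m\ge LM}|V_K(m,m)-Y_Me_K(m)|=o_\PP(\ell^{-1/2}).
\end{equation}

We can now identify $Y_N$ by a comparison with the inside of the disk, as is done for related measures in \cite{CN,LN,LNPZ}.

\begin{prop}\label{mass}
$\sqrt{\log N}\,Y_N\to\M$ in probability.
\end{prop}

\begin{proof}
Take $M=N$, $n=LM$ and $K=Ln$. By \eqref{full} and a summation by parts,
$$\|P_K\|_{(n)}^2=Y_N\sum_me_K(m)e^{-m/n}+O(\Delta_K)=n\big(Y_N+o_\PP(\ell^{-1/2})\big).$$
By Lemma \ref{disk}, the same estimate holds for $\|P_\infty\|_{(n)}^2$. Conclude with Proposition \ref{gauss}.
\end{proof}

\section{Uniform estimates}

\subsection{Uniformity in the scale}
For branching random walks, the analogue of Proposition \ref{mass} is known to fail almost surely \cite{AS}. To control all scales at once we discard the peaks. Let
$$E_M=\{z\in\TT:\ W_M(z)\ge\tfrac65\log\ell\}.$$
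In this subsection $M$, $M'$ and $M_0$ are dyadic.

\begin{prop}\label{scales}
We have
\begin{gather}
\sum_{M\le N}\frac1M\int_{E_M}Z_M^2=O_\PP\big(\ell^{-6/5}\log^2\ell\big),\label{B}\\
\max_{M\le N}\ \log M\int_{E_M}Z_M\le(\M+o_\PP(1))\sqrt\ell .\label{A}
\end{gather}
\end{prop}

\begin{proof}
By \eqref{ZW}, outside an event of arbitrarily small probability, $W_k(z)>-a$ for all $k$ and $z$, with $a$ a constant. Then \eqref{B} follows from \eqref{ZW} and Lemma \ref{walk}(b) with $y=-a$ and $y'=\frac65\log\ell$.

We turn to \eqref{A}. By Proposition \ref{tails}, the scales $M\le N^\delta$ contribute at most $\delta^{1/4}\sqrt\ell$, except with probability $C\delta^{1/12}$. Cover the other scales by finitely many ranges $[M_0,M_0^{1+\varepsilon}]$. In view of Proposition \ref{mass}, it suffices to prove that for $M_0\ge N^\delta$,
\begin{equation}\label{mono}
\max_{M_0\le M\le N}\int_{E_M}Z_M\le Y_{M_0}+o_\PP(\ell^{-1/2}).
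\end{equation}
Put $y_\pm=\frac12\log\ell\pm\sqrt{\log\ell}$. Let $\tau(z)$ be the first dyadic $M\ge M_0$ with $W_M(z)\le y_+$. Let $\upsilon(z)$ be the first integer $k\ge M_0$ with $W_k(z)\le y_-$. By \eqref{ZW} and Proposition \ref{tails}, w.h.p.\ $\upsilon(z)=\infty$ for all $z$.

Consider first the points with $\tau>M$. We have
$$\int_{\tau>M}Z_M\le Y_{M_0}+\sum_{M_0\le M'<M}\int_{\tau>M'}(Z_{2M'}-Z_{M'}),$$
and the last sum is a martingale. Apply Lemma \ref{var} with $\lambda=0$ and $f=\one_{\tau>M'}P_{M'}$. The predictable variation of this martingale is at most
$$C\log\ell\sum_{M'}\frac1{M'}\int_{\tau>M'}Z_{M'}^2+C\ell^{-9}\sup_kY_k^2 .$$
By Lemma \ref{walk}(b), the first term has mean at most $Ce^{-y_+}Y_{M_0}\log\ell$ given $\F_{M_0}$. The variation is therefore $o_\PP(1/\ell)$, and the maximum of the martingale is $o_\PP(\ell^{-1/2})$.

For the other points, consider
$$R_k=\int Z_k\,(W_{k\wedge\upsilon}-y_-)^+\one_{\tau\le k},\qquad k\ge M_0 .$$
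The factor multiplying $Z_k$ is a $\PP^*$-submartingale, so $R$ is a nonnegative $\PP$-submartingale. Optional stopping under $\PP^*$ from time $\tau$, with the bound on the mean overshoot, gives $\E[R_N\mid\F_{M_0}]\le(y_+-y_-+C)Y_{M_0}$. By Doob's inequality, $\max_{k\le N}R_k=O_\PP(\ell^{-1/2}\sqrt{\log\ell})$. When $\upsilon\equiv\infty$, the integral of $Z_M$ over $E_M\cap\{\tau\le M\}$ is at most $2R_M/\log\ell$. This proves \eqref{mono}.
\end{proof}

\subsection{Uniformity in the lag}
For fixed $c\in(0,1)$, and with $I$ ranging over intervals, let
$$\Gamma_k=\max_{|h|\ge k^c}\ \max_I\Big|\sum_{m\in I}a_k(m)\ov{a_k(m+h)}\Big| ,$$
where the $a_k(m)$'s are the coefficients of $P_k$.

\begin{prop}\label{auto}
$\Gamma_N=o_\PP(N/\sqrt{\log N})$.
\end{prop}

This is a relative of the Fourier decay of critical Gaussian chaos, proved in \cite{CCFG,Wong}. Those results concern the limiting measure, and we do not use them. The proof needs the following lemma, which is established at the end of the section.

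\begin{lem}\label{peaks}
If $\log J_0\sim\frac c2\ell$ and $\log M\sim\ell$, then
$$\int Z_M\,\one\Big\{\min_{J_0\le k\le M}W_k\le\ell^{1/4}+1\Big\}=o_\PP(\ell^{-1/2}).$$
\end{lem}

\begin{proof}[Proof of Proposition \ref{auto}]
\emph{Reductions.} By \eqref{full} with $M=\lfloor N/L\rfloor$, the sum of $|a_N(m)|^2$ over any interval of length $\varepsilon N$ is at most $(\varepsilon+o_\PP(1))\M N/\sqrt\ell$, uniformly in the interval. By the Cauchy--Schwarz inequality, we may thus replace the indicators of intervals by finitely many continuous functions of $(m+h)/N$, and these by trigonometric polynomials. So we fix $\lambda$, put $\zeta=e^{\ii\lambda/N}$ and $y=z\ov\zeta$, and it suffices to show that
$$\frac1{\Lambda_N}\sum_ma_N(m)\ov{a_N(m+h)}\zeta^{m+h}=\frac1{\Lambda_N}\int P_N(z)\ov{P_N(y)}z^h$$
is $o_\PP(\ell^{-1/2})$, uniformly in $N^c\le|h|\le N$.

Take dyadic integers $J_0\asymp N^{c/2}$ and $M\asymp N/\ell$. Fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let
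$$\Theta_j(z)=\prod_{J_0\le J\le j,\ J\text{ dyadic}}\chi\big(W_J(z)-\ell^{1/4}\big),\qquad\Theta=\Theta_M .$$
Replacing $y$ by $z$ changes $P_M(y)$ and $Q_M(y)$ by $O(\|P_M\|_2/\ell)$ in $L^2(\TT)$. Hence, by \eqref{mom} and Lemma \ref{peaks},
$$\frac1{\Lambda_N}\int(1-\Theta(z))\,|P_N(z)P_N(y)|=o_\PP(\ell^{-1/2}),$$
and we may insert the factor $\Theta$ in our integral. Define two martingales:
\begin{align*}
U_j(z)&=\Theta(z)\,\E[P_N(z)\ov{P_N(y)}\mid\F_j]/\Lambda_N,&&M\le j\le N,\\
U'_j(z)&=\E[\Theta(z)Z_M(z)\mid\F_j],&&J_0\le j\le M.
\end{align*}
By \eqref{pq}, there is a constant $t$ with $|t|\le1$ and $\|U_M-tU_M'\|_1=O(Y_M/\ell)$.

Call a quantity negligible if it is $O_\PP(\ell^{-p})$ for every $p$. It remains to show that the Fourier coefficients of $U'_{J_0}$, of $U_M'-U_{J_0}'$ and of $U_N-U_M$ are uniformly negligible for $N^c\le|h|\le N$.

The independence of the deformed coefficients under $\PP^*$ gives
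\begin{equation}\label{u}
U_j'=Z_j\Theta_ju_j(W_j),\qquad u_j(w)=\E^*\prod_{j<J\le M,\ J\text{ dyadic}}\chi\big(w+W_J-W_j-\ell^{1/4}\big).
\end{equation}
Here $u_j$ is deterministic, and it is $O(\ell^2)$ together with its first two derivatives. In particular $U'_{J_0}$ is a $C\ell^2$-Lipschitz function of $Z_{J_0}$. By Bernstein's inequality its $h$-th coefficient is at most $C\ell^2J_0Y_{J_0}/|h|$, which is negligible.

\emph{Linearization.} Put $\delta=2^{-\lfloor\ell^{1/5}\rfloor}$. Divide each interval $[J,2J]$, with $J\ge J_0$ dyadic, into $1/\delta$ equal blocks, and stop at $N$. There are $O(\ell/\delta)$ blocks. For a block $[j,j']$, let
$$\Pi(z)=\sum_{j\le i<j'}\alpha_iz^{i-j},\qquad R_i=P_i/P_j,\qquad B=Q_j/P_j .$$
We write $O_p(\cdot)$ for a bound in $L^p$ given $\F_j$, at a fixed point of $\TT$. We have
$$R_{j'}-1=-B\sum_{j\le i<j'}\alpha_iz^{i-j}\ov{R_i}.$$
Burkholder's inequality gives first $R_i-1=O_p(\sqrt\delta)$, and then
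$$R_{j'}=1-B\Pi+O_p(\delta).$$
Also $\Pi(y)=\Pi(z)+O_p(\delta)$ and $Q_{j'}=z^{j'-j}Q_j\ov{R_{j'}}$.

Insert these expansions in \eqref{pq}. Insert them also in \eqref{u}, which can be written $U'_{j'}=Z_j\Theta_j\psi(|R_{j'}|^2)$, where $\psi$ is $\F_j$-measurable and satisfies
$$|\psi'(1)|\le C\ell^2,\qquad|\psi(x)-\psi(1)-\psi'(1)(x-1)|\le C\ell^2(x-1)^2\quad(x>0).$$
After subtracting conditional means, the increment of either martingale over the block takes the form
$$H\Pi+\widetilde H\,\ov\Pi+r .$$
The functions $H,\widetilde H$ are $\F_j$-measurable, and
$$|H|+|\widetilde H|\le C\ell^2G_j,\qquad\E[r\mid\F_j]=0,\qquad\E[|r|^2\mid\F_j]\le C\ell^4\delta^2G_j^2 .$$
Here $G_j=Z_j\Theta_j$ for $U'$, and $G_j(z)=\Theta(z)(Z_j(z)Z_j(y))^{1/2}$ for $U$.

\emph{The remainders.} Doob's inequality with exponent $1+1/\ell$ gives $\E\max_{j\le N}Z_j(z)\le C\ell$. By Burkholder's inequality in $L^1$, for each $z$,
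$$\E\Big|\sum_{\text{blocks}}r\Big|\le C\ell^2\delta\sqrt{\ell/\delta}\ \E\max_jG_j\le C\ell^4\sqrt\delta .$$
So $\|\sum r\|_1$ is negligible, and this bounds all the Fourier coefficients of $\sum r$.

\emph{The linear terms.} For every $h$, the integral $\int z^h\sum H\Pi$ is a sum $\sum\alpha_ix_i$. By Parseval's identity, its bracket is at most $C\ell^4\sum_{\text{blocks}}j^{-1}\int G_j^2$, a quantity which does not depend on $h$. The same holds for the conjugate of $\int z^h\sum\widetilde H\,\ov\Pi$.

At dyadic times $J\in[J_0,M]$, \eqref{ZW} gives $Z_J\Theta_J\le CJe^{-\ell^{1/4}}$. With \eqref{mom}, this yields $\E G_j^2\le\ell^Cje^{-\ell^{1/4}}$ for both martingales. So w.h.p.\ all the brackets are at most $e^{-\ell^{1/4}/2}$. Lemma \ref{subg} with $t=2\ell$ and a union bound over $h$ complete the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{peaks}]
As before, we may assume that $W_k(z)\ge-a$ for all $k$ and $z$. Let $\tau$ be the first $k\ge J_0$ with $W_k\le\ell^{1/4}+1$. We must show that
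$$\PP^*\Big(\min_{k\le M}W_k\ge-a,\ \tau\le M\Big)=o(\ell^{-1/2}).$$
By Lemma \ref{walk}(a), staying above $-a$ until time $J_0$ has probability $O(\ell^{-1/2})$. We show that the rest of the event has probability $o(1)$ given $\F_{J_0}$, uniformly. Let $M_1=\lfloor M^{1-\varepsilon}\rfloor$ with $\varepsilon$ small.

If $\tau\le M_1$, Lemma \ref{walk}(a) applied after $\tau$ gives a probability $O(\ell^{1/4}/\sqrt{\varepsilon\ell})$. If $M_1<\tau\le M$, then for large $N$ either $|W_{M_1}|\le2\varepsilon^{1/4}\sqrt\ell$ or $\max_{M_1\le k\le M}|W_k-W_{M_1}|>\varepsilon^{1/4}\sqrt\ell$. By the Berry--Esseen and Kolmogorov inequalities, this has probability at most $C\varepsilon^{1/4}+o(1)$. Let $\varepsilon\to0$.
\end{proof}

\section{Limiting height}

\begin{thm}\label{main}
As $N\to\infty$,
$$\frac{\mathcal H_N^2}{\sqrt{\log N}}\to\M\qquad\text{and}\qquad\frac{\max_{n\le N}|A(n)|^2}{\sqrt{\log N}}\to\M\qquad\text{in probability}.$$
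In particular, for every $x>0$,
$$\PP\big(\mathcal H_N\le x(\log N)^{1/4}\big)\longrightarrow\exp\Big(-\frac1{\sqrt\pi\,x^2}\Big).$$
\end{thm}

The theorem rests on four lemmas, proved in the next two subsections. In their statements $n$ is dyadic.

\begin{lem}\label{late}
W.h.p., for all $n\le N$, $m\in(n,2n]$ and $K\in\{n,Ln\}$,
$$|A(m)-a_K(m)|^2\le L^{1/2}\,\frac nK\,Y_n\log(n\ell^2).$$
The same holds with $c_m$ in place of $A(m)$, provided $m\le N/2$ and $K<N$.
\end{lem}

\begin{lem}\label{middle}
Uniformly in $\exp(\ell^{4/5})\le n\le N$ and $m\in(n,2n]$,
$$|a_{Ln}(m)|^2\le(\M+o_\PP(1))\sqrt\ell .$$
\end{lem}

\begin{lem}\label{top}
Uniformly in $N/(2L)\le m\le N/2$, we have $|c_m|^2\le(\M+o_\PP(1))\sqrt\ell$.
\end{lem}

\begin{lem}\label{lower}
If $n$ is the largest dyadic integer with $Ln<N$, then
$$\max_{n<m\le2n}|a_{Ln}(m)|^2\ge(\M-o_\PP(1))\sqrt\ell .$$
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
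By symmetry we only consider $c_m$ for $m\le N/2$. The coefficients of degree $0$ and $1$ are $O_\PP(1)$.

For $n<\exp(\ell^{4/5})$, use Lemma \ref{late} with $K=n$, noting that $a_n(m)=0$. By Proposition \ref{tails}, $|A(m)|^2$ and $|c_m|^2$ are $O_\PP(L^{1/2}\ell^{2/5})=o_\PP(\sqrt\ell)$, uniformly in this range.

For larger $n$, use Lemma \ref{late} with $K=Ln$. Again by Proposition \ref{tails}, it shows that $A(m)-a_{Ln}(m)=o_\PP(\ell^{1/4})$ uniformly, and likewise for $c_m$ when $Ln<N$. The upper bounds now follow from Lemmas \ref{middle} and \ref{top}, and the lower bounds from Lemma \ref{lower}. The limit law is given by Proposition \ref{gauss}.
\end{proof}

\begin{rem}
Passing to a subsequence, we get $\limsup_n|A(n)|/(\log n)^{1/4}\ge\sqrt\M>0$ almost surely. We do not claim an almost sure upper bound with this constant.
\end{rem}

\subsection{The upper bound}

\begin{proof}[Proof of Lemma \ref{late}]
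Let $S=\sup_{k\ge n}\sum_{j\le2n}|a_k(j)|^2$. Lemma \ref{disk} with $p\ge8/\theta$ shows that w.h.p.\ $S\le L^{1/4}nY_n$ for all dyadic $n\le N$. The variable $\Omega=1+\sup_KK\sum_{k\ge K}\omega_k$ is almost surely finite, because the sums of $|\alpha_k|^2$ over dyadic intervals are almost surely bounded.

For the solution $P$, the Christoffel--Darboux identity shows that $D_k(m,m)\ge0$. Clearly $D_k(m,m)\le S$ for $k\ge n$. By \eqref{CD}, the bracket of $a_{K'}(m)-a_K(m)$ is at most $C\Omega S/K$ for all $K\le K'\le\infty$.

For $m\le N/2$ we must also treat the second term in \eqref{cn}. The quantity $D_k(N-m,N-m)$ vanishes for $k<N-m-1$. For $N-m-1\le k\le N-2$, it equals $\sum_{j\ge N-m}(|b_k(j)|^2-|a_k(j)|^2)$, which is at most $S$. So the bracket of $a_{N-1}(N-m)$ is at most $C\Omega S/N$.

All these martingales start at time $n$ or later. Apply Lemma \ref{subg} with $v=\frac12L^{1/2}(n/K)Y_n$ and $t=\log(n\ell^2)$. The total probability of failure is $o(1)+O(1/\ell)$.
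\end{proof}

\begin{proof}[Proof of Lemma \ref{middle}]
Put $M=n/L$ and $K=Ln$. Let $\mathcal V$ be the Fourier multiplier equal to $1$ on $[0,M]$, to $0$ outside $(-M,2M)$, and affine in between. Its kernel is a sum of two modulated Fej\'er kernels, so it has $L^1$ norm at most $2$. Split
$$P_M=f+g,\qquad f=\mathcal V(\one_{E_M}P_M),\qquad g=\mathcal V(\one_{\TT\setminus E_M}P_M).$$
Then $a_K(m)=\widehat f_K(m)+\widehat g_K(m)$, where $f_K$ and $g_K$ are issued from $f$ and $g$ at time $M$.

The peaks are handled in $L^1$. Outside $E_M$, \eqref{ZW} gives $|P_M|\ge C^{-1}M\ell^{-3/5}$. Hence $\|g\|_1\le C\ell^{3/5}Y_M=O_\PP(\ell^{1/5})$, uniformly in $n$, by Proposition \ref{tails}. By \eqref{mom} and Minkowski's inequality,
$$\E\big[\|g_K\|_1^{50}\mid\F_M\big]\le L^C\|g\|_1^{50}.$$
So w.h.p.\ $\|g_K\|_1\le\ell^{1/25}\|g\|_1$ at every scale. It follows that $|\widehat g_K(m)|=O_\PP(\ell^{6/25})=o_\PP(\ell^{1/4})$, uniformly.

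For $f$ we have $\sigma^2\le\int_{E_M}Z_M$ and $\|f\|_4\le2\|\one_{E_M}P_M\|_4$. By \eqref{B}, the sum of the $\kappa^2$'s over all scales is $O_\PP(\ell^{-6/5}\log^3\ell)$. With $\Xi_M$ as in Proposition \ref{bracket}, Chebyshev's inequality gives
$$\sum_M\PP\big(\Xi_M>\ell^{-11/20}\mid\F_M\big)=O_\PP\big(L^C\ell^{-1/10}\log^3\ell\big)=o_\PP(1).$$
The partial sums of this series are adapted. Stopping when they exceed a small constant, we see that w.h.p.\ $\Xi_M\le\ell^{-11/20}$ at every scale.

Apply Lemma \ref{subg} to $\widehat f_K(m)$, with
$$v=(1+C/L)\int_{E_M}Z_M+\ell^{-11/20},\qquad t=\log(n\ell^2)=\log M+O(\log\ell).$$
W.h.p.\ $|\widehat f_K(m)|^2\le(1+\varepsilon)vt$ for all $n$ and $m$. By \eqref{A}, $vt\le(\M+o_\PP(1))\sqrt\ell$ uniformly.
\end{proof}

\begin{proof}[Proof of Lemma \ref{top}]
Take $M=\lfloor N/(2L^2)\rfloor$, $f=P_M$ and $V=V_{N-1}$. By \eqref{cn}, $\Re(uc_m)$ is the real part of a sum whose bracket is at most
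$$V(m,m)+V(N-m,N-m)+2|V(m,N-m)| .$$
By \eqref{full} and Proposition \ref{mass}, the first two terms are $Y_M(1-m/N+o_\PP(1))$ and $Y_M(m/N+o_\PP(1))$, uniformly in $m$. Fix $\varepsilon>0$.

If $m\le\varepsilon N$, the Cauchy--Schwarz inequality gives $|V(m,N-m)|\le(\sqrt\varepsilon+o_\PP(1))Y_M$.

If $m\ge\varepsilon N$ and $N-2m\ge N^{1/4}$, then $|D_k(m,N-m)|\le2\Gamma_k$, with $c=1/4$. By \eqref{CD},
$$|V(m,N-m)|\le2s_{N-2}\Gamma_{N-2}+2\sum_{\varepsilon N-1\le k<N}\omega_k\Gamma_k .$$
In this range the variables $\Gamma_k\sqrt\ell/N$ have a tight maximum, since $\Gamma_k\le\Lambda_kY_k$. They tend to $0$ in probability, uniformly in $k$, by Proposition \ref{auto}. Moreover $\omega_k$ is independent of $\Gamma_k$ and has mean $O(k^{-2})$. Truncating $\Gamma_k$ and taking expectations shows that the right side is $o_\PP(\ell^{-1/2})$.

In both cases we apply Lemma \ref{subg} with $v=(1+3\sqrt\varepsilon)Y_M$ and $t=(1+\varepsilon)\ell$. There remain at most $N^{1/4}$ values of $m$. For them the bracket is at most $(2+o_\PP(1))Y_M$, and we take $t=\ell/3$. Since $\ell Y_M=(\M+o_\PP(1))\sqrt\ell$, the lemma follows on letting $\varepsilon\to0$.
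\end{proof}

\subsection{The lower bound}
As in \cite{H23,Ger}, we expose a conditionally Gaussian field and bound its covariances. One conditioning captures only part of the variance. We therefore repeat it over many blocks of time and keep the best indices after each block, in the manner of the multiscale selection of \cite{BDG}.

\begin{proof}[Proof of Lemma \ref{lower}]
Put $M=n/L$ and $\sigma^2=Y_M$, so that $\sigma^2\ell=(\M+o_\PP(1))\sqrt\ell$. Fix a large integer $T$, a small $\delta$ with $1/\delta$ dyadic, and a small $c>0$. Let $K_i=(1+i\delta)n$ for $1\le i\le r$, where $K_r=Tn$. We consider only degrees $m\in(n,K_1]$.

\emph{Reduction to Gaussian fields.} By \eqref{full}, the difference between $a_{Ln}(m)$ and $a_{K_r}(m)-a_{K_1}(m)$ has bracket at most $(\delta+2/T+o_\PP(1))\sigma^2$, uniformly in $m$. In the sum
$$a_{K_r}(m)-a_{K_1}(m)=-\sum_{i=1}^{r-1}\ \sum_{K_i\le k<K_{i+1}}\alpha_k\,\ov{a_k(k+1-m)},$$
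replace $a_k$ by $a_{K_i}$. The indices $k+1-m$ occurring in block $i$ all lie in an interval $I_i$ of length $2\delta n$. For every $m$, the bracket of the error is thus at most
$$\mathcal E=\frac1n\sum_i\sum_{u\in I_i}\ \max_{K_i\le k\le K_{i+1}}|a_k(u)-a_{K_i}(u)|^2 .$$
Doob's inequality, \eqref{coef} and \eqref{mean} give $\E[\mathcal E\mid\F_M]\le CT\delta\sigma^2$. So $\mathcal E\le\sqrt\delta\,\sigma^2$, except with probability $CT\sqrt\delta$.

Next, write $\alpha_k=\xi_k/(|\xi_k|^2+\xi_k')^{1/2}$, where $\xi_k$ is a standard complex Gaussian and $\xi'_k$ is an independent Gamma$(k+1)$ variable. Enlarge $\F_k$ to include $\xi_j$ and $\xi_j'$ for $j<k$. We have $\E|\alpha_k-\sqrt{s_k}\,\xi_k|^2\le Ck^{-2}$ for large $k$. By the Cauchy--Schwarz inequality, replacing $\alpha_k$ by $\sqrt{s_k}\,\xi_k$ in the frozen sums costs $O_\PP(\ell^{-1/4})$, uniformly in $m$. Set
$$X_i(m)=-\Re\sum_{K_i\le k<K_{i+1}}\sqrt{s_k}\,\xi_k\,\ov{a_{K_i}(k+1-m)} .$$
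By Lemma \ref{subg} with $t=2\ell$, outside an event of probability $CT\sqrt\delta+o(1)$,
\begin{equation}\label{red}
\max_{n<m\le K_1}\Big|\Re a_{Ln}(m)-\sum_{i=1}^{r-1}X_i(m)\Big|\le C\big(\delta^{1/4}+T^{-1/2}\big)\sigma\sqrt\ell ,
\end{equation}
where $C$ is absolute.

\emph{Covariances.} Given $\F_{K_i}$, the field $X_i$ is centered Gaussian. In block $i$ we have $e_{K_i}(k+1-m)\ge(1-\delta)n/(K_i+1)$. By \eqref{full}, w.h.p.\ all the conditional variances of $X_i$ are at least $\frac12(1-c)v_i\sigma^2$, where
$$v_i=(1-\delta)\frac{\delta n^2}{K_iK_{i+1}},\qquad v:=\sum_{i=1}^{r-1}v_i=(1-\delta)\Big(\frac1{1+\delta}-\frac1T\Big).$$
If $|m-m'|\ge N^c$, a summation by parts bounds the conditional covariance of $X_i(m)$ and $X_i(m')$ by $\Gamma_{K_i}/n$. By Proposition \ref{auto}, w.h.p.\ all these correlations are at most $c$.

\emph{Selection.} Let $\mathcal S_1\subset(n,K_1]$ be a set of at least $N^{1-2c}$ integers at mutual distances at least $N^c$. Put $p_i=(1-3c)v_i/v$. Suppose that an $\F_{K_i}$-measurable set $\mathcal S_i\subset\mathcal S_1$ has been chosen. Divide it into groups of size $\lceil N^{p_i}\rceil$, discarding the remainder.

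Within a group, apply Slepian's inequality to the normalized variables, comparing them with a Gaussian vector whose correlations all equal $c$. With conditional probability $1-o(1)$, the maximum of the normalized variables exceeds $(2(1-2c)p_i\ell)^{1/2}$. The group then contains an $m$ such that
$$X_i(m)\ge(1-3c)\,v_i\,\sigma\sqrt{\ell/v}.$$
By Markov's inequality, w.h.p.\ this happens in at least half of the groups. Let $\mathcal S_{i+1}$ consist of one such $m$ from each of these groups. Then $|\mathcal S_{i+1}|\ge|\mathcal S_i|N^{-p_i}/8$.

Since $\sum p_i=1-3c$ and $r$ is fixed, w.h.p.\ $|\mathcal S_r|\ge8^{-r}N^c\ge1$. Any $m\in\mathcal S_r$ satisfies
$$\sum_{i=1}^{r-1}X_i(m)\ge(1-3c)\sqrt v\,\sigma\sqrt\ell .$$
Combine this with \eqref{red}. Then let $\delta\to0$, $T\to\infty$ and $c\to0$, in this order.
\end{proof}

\end{document}
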